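\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\kk}{\Bbbk}
\newcommand{\E}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cM}{\mathcal M}
\newcommand{\fS}{\mathfrak S}
\newcommand{\Ch}{\mathrm{Ch}}
\newcommand{\Spr}{\mathrm{Spr}}
\newcommand{\Sk}{\mathrm{Sk}}
\newcommand{\Hilb}{\mathrm{Hilb}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\mult}{\mathrm{mult}}
\newcommand{\qdim}{\dim_{q,t}}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}
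\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\ind}{ind}

\begin{document}

\title[Horizontal traces and character varieties]{Horizontal traces, surfaces, and the mixed Hodge polynomials of character varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The horizontal trace of a $2$-category is its value on a circle, and gluing pairs of pants turns it into invariants of closed surfaces. We compute these invariants, in derived form, for the categorified Hecke algebra of $\GL_N$. Their bigraded dimensions are given by the hook formula of Hausel and Rodriguez-Villegas. We deduce the conjecture of these authors on the mixed Hodge polynomials of twisted character varieties, in every rank.
\end{abstract}

\maketitle

\section{Introduction}

A category can be decategorified in several ways, and they retain different information. The split Grothendieck group records only objects. The trace also records endomorphisms. Beliakova, Habiro, Lauda and \v Zivkovi\'c showed that the trace of categorified quantum $\mathfrak{sl}_2$ is the current algebra \cite{BHLZ}.

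The same paper introduces a further operation on $2$-categories, the \emph{horizontal trace}. This is a category whose morphisms are diagrams on an annulus. Its authors observe that it should govern skein modules on other surfaces, and they propose to study these modules.

We consider this problem in type $A$. The weight $(1^N)$ part of the Schur quotient of categorified quantum $\mathfrak{sl}_N$ is the category of Soergel bimodules \cite{MSV}. Its derived horizontal trace \cite{GHW} is the category $\Ch$ of graded unipotent character sheaves on $\GL_N$ \cite{BZN,HL2}. A pair of pants gives a product $m$ and a coproduct $\Delta$ on $\Ch$. A disk gives an ind-object $\E$ and a functional $\Gamma$. Cutting a closed surface of genus $g$ into these pieces leads to the \emph{surface module}
\[
 \Sk_{g,N}=\Gamma\big((m\Delta)^g\E\big),
\]
as in the character field theory of \cite{BZN,BZGN}. We take this formula as the definition; see Section \ref{sec:trace}. A comparison with a diagrammatic definition is neither used nor proved here.

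The cohomology of $\Sk_{g,N}$ is graded by weight and by degree, recorded by variables $q$ and $t$. Put $\xi=qt^2$. For a box $\square$ of a partition $\lambda$ with arm length $a$ and leg length $l$, put
\[
 u_\square=q^{a+l+1}t^{2a},\qquad v_\square=t^2u_\square,
\]
and define
\[
 \Omega_\lambda=\prod_{\square\in\lambda}\xi^{(1-g)(2a+1)}\,
 \frac{(1+tu_\square)^{2g}}{(1-u_\square)(1-v_\square)}.
\]
We fix $g\ge2$. Our sheaves live in characteristic $p$, where $p$ is large with respect to $g$ and $N$.

\begin{thm}\label{thm1}
The bigraded dimension of $\Sk_{g,N}$ is $\sum_{|\lambda|=N}\Omega_\lambda$.
\end{thm}

We now turn to character varieties. For a primitive $n$th root of unity $\zeta_n$, let
\[
 \cM_n=\big\{(a_1,b_1,\dots,a_g,b_g)\in\GL_n(\mathbb C)^{2g}\;\big|\;[a_1,b_1]\cdots[a_g,b_g]=\zeta_n\big\}/\mathrm{PGL}_n(\mathbb C).
\]
This is a smooth affine variety. Its cohomology is of Hodge--Tate type \cite{She}, so its mixed Hodge numbers are the coefficients of
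\[
 W_n(q,t)=\sum_{i,j}\dim \mathrm{gr}^W_{2i}H^j(\cM_n)\,q^it^j .
\]
Let $\Exp$ be the plethystic exponential, in which odd powers of $t$ count as odd. Thus $\Exp$ takes the series of a graded super vector space to the series of its symmetric algebra. The main application is the following.

\begin{thm}\label{thm2}
We have
\[
 \sum_\lambda\Omega_\lambda\, s^{|\lambda|}
 =\Exp\Big(\sum_{n\ge1}\frac{\xi^{(1-g)n^2}\,W_n(q,t)}{(1-q)(1-\xi)}\,s^n\Big).
\]
\end{thm}

This is the conjecture of Hausel and Rodriguez-Villegas \cite[Conjecture 4.2.1]{HRV}. To recover their formulation, put $z=q^{1/2}$ and $w=-1/(tq^{1/2})$ and transpose $\lambda$.

They proved the case $n=2$ and the specialization $t=-1$. The specialization $q=1$ is due to Schiffmann and Mellit \cite{Sch,Mel}, and we use it. Genus zero is treated in \cite{HRV}, and genus one in \cite{CRV,RW}. The pure part of the cohomology is studied in the recent paper \cite{SV}. To our knowledge the two-variable formula was open for general $n$. We do not treat the extension to punctured surfaces proposed in \cite{HLRV}.

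Here are three consequences of the theorems.
\begin{itemize}
\item The polynomials defined by the plethystic logarithm of the hook series have non-negative coefficients in $q$ and $t$.
\item The hook formula computes the perverse filtration on the cohomology of the Hitchin system, by the $P=W$ theorem \cite{MS,HMMS}. This was predicted in \cite{CDP}.
\item As a bigraded space, $\bigoplus_N\Sk_{g,N}$ is the symmetric algebra on shifted copies of the $H^*(\cM_n)$, each tensored with a polynomial ring in two variables.
\end{itemize}

The proof squeezes $\Sk_{g,N}$ between the two sides of Theorem \ref{thm2}. The upper bound comes from the Hilbert scheme of points in the plane. Its relation to the horizontal trace was predicted in \cite{GNR} and established in \cite{HL2}, and its relevance to the hook formula goes back to \cite{HRV,HLRV,CDP}. We do not need to identify convolution with the tensor product on the Hilbert scheme. The cell filtration, together with the unit and counit axioms, already bounds the effect of a handle. The lower bound combines Markman's generation theorem \cite{Mar} with a product and a localization argument of the kind used for cohomological Hall algebras \cite{Dav}. Mellit's theorem then forces the two bounds to agree.

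The first two sections below set up graded categories and define the surface modules. In Section \ref{sec:upper} we show that $\Ch$ has an upper-triangular structure and obtain the upper bound. Section \ref{sec:char} maps the surface modules onto the cohomology of character varieties. Section \ref{sec:lower} contains the lower bound and the proofs of both theorems.

\section{Graded categories}

\subsection{Graded complexes}
Let $\kk=\overline{\mathbb Q}_\ell$. A \emph{graded complex} is a complex of $\kk$-vector spaces with an additional $\mathbb Z$-grading, the \emph{weight}. We put
\[
 \qdim V=\sum_{w,j}\dim H^j(V)_w\,q^{w/2}t^j .
\]
Rational functions are expanded in increasing powers of $q$, and $\le$ between series is meant coefficientwise. For a monomial $\mathsf m$, we write $\mathsf mV$ for the shift of $V$ with series $\mathsf m\qdim V$.

A \emph{graded category} is a stable $\infty$-category linear over graded complexes. The symbols $\Hom$ and $\End$ denote graded complexes, and tensor products are derived. All functors are exact and linear. We write $\langle S\rangle$ for the thick subcategory generated by the shifts of the objects in $S$. We write $\wh\cJ$ for the ind-completion of $\cJ$, and extend functors to ind-completions by continuity.

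Let $\cJ$ be a thick subcategory of a graded category $\mathcal D$. Every $M\in\wh{\mathcal D}$ lies in a unique triangle $M'\to M\to M''$ with $M'\in\wh\cJ$ and $M''$ in the right orthogonal $\cJ^\perp$. We call $M'$ the \emph{projection} of $M$ to $\wh\cJ$.

\subsection{Tools for estimating dimensions}

\begin{defn}
Let $f$ be a series with non-negative coefficients. We write $M\preccurlyeq fX$ if $M$ is the colimit of a finite or infinite sequence $0=M_0\to M_1\to\cdots$ whose cones have the form $\mathsf m_iX$, with $\sum_i\mathsf m_i\le f$.
\end{defn}

Continuous functors preserve this relation. If $M\preccurlyeq fX$ and $X\preccurlyeq f'X'$ with $f'$ a Laurent polynomial, then $M\preccurlyeq ff'X'$. For graded complexes, $M\preccurlyeq fX$ implies $\qdim M\le f\qdim X$.

Call a graded dg algebra $A$ \emph{positive} if its cohomology is $\kk$ in weight zero and vanishes in negative weights. Such an algebra has a canonical augmentation. Every module with one-dimensional cohomology is a shift of the augmentation module $\kk$.

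\begin{lem}\label{minimal}
If $A$ is positive and $M$ is a perfect $A$-module, then $M\preccurlyeq\qdim(M\otimes_A\kk)\,A$.
\end{lem}

\begin{proof}
Suppose $M\ne0$, and let $w$ be the lowest weight in $H^*(M)$. Then $M$ and $M\otimes_A\kk$ have the same cohomology in weight $w$. A basis of it defines a map to $M$ from a finite free module. This map is injective on cohomology after applying $-\otimes_A\kk$. Pass to its cone and use induction on the dimension of $H^*(M\otimes_A\kk)$.
\end{proof}

\subsection{Graded sheaves}
We work over $\overline{\mathbb F}_p$ with $p\ne\ell$. To a quotient stack $\mathfrak X$, Ho and Li \cite{HL1} attach a graded category $D(\mathfrak X)$ of constructible graded sheaves. It is generated by objects defined by mixed $\ell$-adic complexes. For such objects, the cohomology of $\Hom$ is the usual Ext group over $\overline{\mathbb F}_p$, graded by Frobenius weights. In this notation $\xi F=F[-2](-1)$.

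The operations $f^*$, $f^!$, $\otimes$, $\mathbb D$ and, for representable $f$, the operations $f_*$, $f_!$ satisfy the usual identities. Equivariant cohomology with coefficients in an ind-object is defined by continuity.

\section{The horizontal trace and its surface modules}\label{sec:trace}

\subsection{Character sheaves}
Let $G=\GL_N$, with Borel subgroup $B$, diagonal torus $T$ and Weyl group $W$. For a standard Levi subgroup $L$, put $B_L=B\cap L$ and $d_L=\dim L/B_L$, and let $W_L$ be its Weyl group. Put $d=d_G$. The notation $L/L$ means the adjoint quotient stack.

The functor $\Ind_T^L$ pulls back from $T/T$ to $B_L/B_L$ and pushes forward to $L/L$. Put
\[
 \Spr_L=\Ind_T^L\kk,\qquad \Ch_L=\langle\Spr_L\rangle .
\]
We omit the subscript $G$. The Springer action gives $\Spr=\bigoplus_\lambda\chi_\lambda\otimes V^\lambda$, where $V^\lambda$ runs over the irreducible representations of $W$. We normalize the action so that $\chi_{(N)}$ is the constant sheaf.

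\begin{thm}[Ho--Li \cite{HL2}]\label{formal}
The graded dg algebra $\End(\Spr)$ is formal, with cohomology
\[
 \cA=H_T^*(T)\rtimes W=\kk[x_1,\dots,x_N,\theta_1,\dots,\theta_N]\rtimes W .
\]
\end{thm}

Here the $x_i$ are even of degree $\xi$ and the $\theta_i$ are odd of degree $qt$. Thus $\wh\Ch$ is the derived category of graded $\cA$-modules.

\subsection{Surface modules}
Consider the multiplication $\mult\colon(G\times G)/G\to G/G$ and the projection $\pi\colon(G\times G)/G\to G/G\times G/G$. Define
\begin{gather*}
 m=\mult_*\pi^*,\qquad \Delta=\pi_*\mult^!,\\
 F*F'=m(F\boxtimes F'),\qquad F*_!F'=\mult_!\pi^*(F\boxtimes F').
\end{gather*}
Both convolutions are commutative up to isomorphism. Their unit is the skyscraper sheaf $\delta_1$. Put $\Gamma=\Hom(\delta_1,-)$. Let $F^\vee$ be the pullback of $\mathbb DF$ by inversion. For constructible $F$ and $F'$, adjunction gives
\begin{equation}\label{adj}
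\begin{split}
 \Hom(F\boxtimes F',\Delta K)&=\Hom(F*_!F',K),\\
 \Hom(F,K*F')&=\Hom(F*_!F'^\vee,K).
\end{split}
\end{equation}

Let $C$ be either the trivial subgroup or the center of $G$. Put $f_C=1$ in the first case and $f_C=1-q$ in the second. Let $\delta_C$ be the constant sheaf on $C$, extended by zero. Let $\E^C_L$ be the projection of $\delta_C\in D(L/L)$ to $\wh{\Ch}_L$.

\begin{defn}
We put $\Sk^C_{g,N}=\Gamma\big((m\Delta)^g\E^C_G\big)$ and $\Sk_{g,N}=\Sk^1_{g,N}$.
\end{defn}

The version with $C$ equal to the center is needed only at the last step of the proof. Put $Y_L=L^{2g}$, let $\mu_L\colon Y_L\to L$ be the product of commutators, and let
\[
 S_L=H^*_L(Y_L,\mu_L^!\E^C_L).
\]

\begin{lem}\label{geometric}
The cohomology of $\Sk^C_{g,N}$ is $\xi^{gN^2}S_G$.
\end{lem}

\begin{proof}
By smooth base change, $m\Delta F$ is the direct image under
\[
 (a,b,h)\mapsto a\,hbh^{-1}
\]
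of the $*$-pullback of $\mult^!F$ to $G^3$. In the coordinates $c=ab$, $b$, $h$, this pullback is $\xi^{N^2}F\boxtimes\omega_{G^2}$ and the map is $c\,[b^{-1},h]$. Hence $(m\Delta)^gF=\xi^{gN^2}F*\mu_{G*}\omega$. Inversion on $G$ lifts to an automorphism of $Y_G$, so $(\mu_{G*}\omega)^\vee=\mu_{G!}\kk$. Now apply \eqref{adj}.
\end{proof}

\subsection{Cells}
Write $\ge$ for the dominance order on partitions of $N$, and fix a total order $\succeq$ refining it. Put
\[
 \Ch_{\succeq\lambda}=\langle\chi_\nu\mid\nu\succeq\lambda\rangle,\qquad
 \Ch_{\succ\lambda}=\langle\chi_\nu\mid\nu\succ\lambda\rangle .
\]
For thick subcategories $\cJ,\cJ'$, let $\cJ\boxtimes\cJ'$ be the thick subcategory generated by exterior products. By the K\"unneth formula, its ind-completion is the tensor product of $\wh\cJ$ and $\wh{\cJ'}$.

\begin{lem}\label{ideal}
Let $\cJ$ be $\Ch_{\succeq\lambda}$ or $\Ch_{\succ\lambda}$. Then $\cJ$ is stable under $*$ and $*_!$ with any object of $D(G/G)$, and $\Delta\cJ\subset\cJ\boxtimes\cJ$. Moreover $\cJ^\perp$ is stable under $*$ with any ind-object.
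\end{lem}

\begin{proof}
Let $P$ be a parabolic subgroup of type $\nu$. Define $\tr\colon D(P\backslash G/P)\to D(G/G)$ by pulling back to the adjoint quotient of $G$ by $P$ and pushing forward. The object $I_\nu=\tr(\kk_P)$ is a sum of the $\chi_\rho$ with $\rho\ge\nu$, and each of them occurs.

We claim that $\tr$ takes values in $\langle I_\nu\rangle$. Its source is generated by the intersection complexes $K$ of the double cosets. The complex $\tr K$ is pure, and its constituents are unipotent character sheaves. For $\GL_N$ these are exactly the $\chi_\rho$, and their trace functions are the unipotent characters with the same labels \cite{Lus}. Over each finite field, the trace function of $\tr K$ is the character of the permutation module on $G/P$, twisted by a Hecke operator. It therefore involves only the labels $\rho\ge\nu$. Purity excludes cancellation over all finite fields at once, which proves the claim.

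Let $F\in D(G/G)$. The convolution of $\kk_P$ with $F$ is equivariant under left translation and conjugation by $P$, so it descends to $P\backslash G/P$. Applying $\tr$ to the descended complex gives $I_\nu*F$. The same holds for $*_!$.

By base change, $\Delta I_\nu$ is a shift of the direct image of the dualizing complex of
\[
 \{(a,b,h)\in G\times G\times P\mid ahb\in P\}/(P\times P).
\]
The action of $P\times P$ on this variety extends to $P^4$, by
\[
 (a,b,h)\mapsto(p_1ap_2^{-1},\,p_3bp_4^{-1},\,p_2hp_3^{-1}).
\]
Hence $\Delta I_\nu=(\tr\boxtimes\tr)K'$ for a complex $K'$ on $(P\backslash G/P)^2$. Such complexes are generated by exterior products of intersection complexes. So $\Delta I_\nu\in\langle I_\nu\rangle\boxtimes\langle I_\nu\rangle$.

Since $\cJ$ is generated by some of the $I_\nu$, the first assertions follow. The last one follows from \eqref{adj}.
\end{proof}

Define the \emph{cell category} $\Ch_\lambda=\wh\Ch_{\succeq\lambda}\cap\Ch_{\succ\lambda}^\perp$. For an ind-object $M$, let $M_{\succ\lambda}\to M_{\succeq\lambda}$ be its two projections, and let $M_\lambda\in\Ch_\lambda$ be the cone. An object $M\in\wh\Ch$ has a finite filtration with quotients $M_\lambda$. The object $(\chi_\lambda)_\lambda$ is a compact generator of $\Ch_\lambda$. Put $\delta_\lambda=(\delta_1)_\lambda=(\E^1_G)_\lambda$.

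\begin{lem}\label{unit}
Let $X$ be a compact generator of $\Ch_\lambda$, and put $A=\End(X)$.
\begin{enumerate}
\item We have $X*\delta_\lambda\cong X$.
\item There is a perfect $A\otimes A$-module $Q$ with $\Delta X\cong Q\otimes_{A\otimes A}(X\boxtimes X)$. It satisfies $Q\otimes_A\Gamma(X)\cong A$, where the tensor product is over the second copy of $A$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Convolve $X$ with the cone of $(\delta_1)_{\succeq\lambda}\to\delta_1$. By Lemma \ref{ideal}, the result lies in both $\wh\Ch_{\succeq\lambda}$ and $\Ch_{\succeq\lambda}^\perp$, so it is zero. Similarly $X*(\delta_1)_{\succ\lambda}$ lies in both $\wh\Ch_{\succ\lambda}$ and $\Ch_{\succ\lambda}^\perp$, and is zero.

(2) Let $\mathcal K\subset\Ch_{\succeq\lambda}\boxtimes\Ch_{\succeq\lambda}$ be generated by the exterior products with one factor in $\Ch_{\succ\lambda}$. Its right orthogonal in the ind-completion is generated by $X\boxtimes X$, and is the category of $A\otimes A$-modules.

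Put $\chi=\chi_\lambda$. By Lemma \ref{ideal} we have $\Delta(\chi_{\succ\lambda})\in\wh{\mathcal K}$. By that lemma and \eqref{adj}, $\Delta$ sends $\Ch_\lambda$ to $\mathcal K^\perp$. So $\Delta((\chi_\lambda)_\lambda)$ is the localization of the compact object $\Delta\chi$, and is compact in $\mathcal K^\perp$. Since $X\in\langle(\chi_\lambda)_\lambda\rangle$, the module $Q$ exists and is perfect.

For $F\in\Ch$, the K\"unneth formula and \eqref{adj} give natural isomorphisms
\[
 \Hom\big(F,(\mathrm{id}\boxtimes\Gamma)\Delta X\big)=\Hom(F\boxtimes\delta_1,\Delta X)=\Hom(F,X).
\]
Hence $(\mathrm{id}\boxtimes\Gamma)\Delta X\cong X$, which is the last assertion.
\end{proof}

\section{Upper-triangular structure of the horizontal trace}\label{sec:upper}

\subsection{The Hilbert scheme}
Let $\Hilb$ be the Hilbert scheme of $N$ points in the plane over $\kk$, with coordinates $x,y$. The two-dimensional torus $\mathbb T$ acts on it. We label the characters of $\mathbb T$ by monomials, giving $x$ the label $\xi$ and $y$ the label $q^{-1}$. A complex of $\mathbb T$-modules can then be \emph{collapsed} to a graded complex: a vector of character $\mathsf m$ in cohomological degree $j$ is placed in degree $\mathsf mt^j$.

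Put $R=\kk[x_1,\dots,x_N,y_1,\dots,y_N]\rtimes W$. We use the following results of Haiman \cite{Hai1,Hai2}, which rest in part on \cite{BKR}. The isospectral Hilbert scheme is Cohen--Macaulay, and is finite and flat over $\Hilb$. Let $\cP$ be the direct image of its structure sheaf. Then
\[
 \Phi=R\Gamma(\cP\otimes-)
\]
is an equivalence from $\mathbb T$-equivariant quasi-coherent complexes to complexes of bigraded $R$-modules. It sends $\cO$ to $\kk[x,y]$ and $\cP^\vee$ to $R$. The sign-isotypic part of $\cP$ is $\cO(1)$, the determinant of the tautological bundle.

Let $Z\subset\Hilb$ be the locus of ideals $I$ for which $y$ is nilpotent on $\kk[x,y]/I$. Let $Z_\lambda\subset Z$ be the locus where $y$ has Jordan type $\lambda'$, the transpose of $\lambda$. The monomials $x^iy^j$ with $i<\lambda_{j+1}$ form a basis modulo a monomial ideal $J_\lambda\in Z_\lambda$. Let $U_\lambda$ be the affine open set on which these monomials form a basis.

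The following facts are standard \cite{ES,Nak,Hai1}. The cotangent space at $J_\lambda$ has characters $v_\square$ and $u_\square^{-1}$, for $\square\in\lambda$. The set $Z_\lambda\subset U_\lambda$ is the attracting cell of $J_\lambda$, an affine space with coordinates of characters $v_\square$. On $U_\lambda$, the bundle $\cO(1)$ is trivial with character
\[
 o_\lambda=\prod_{\square\in\lambda}\xi^aq^{-l}.
\]

On $Z_\nu$ the rank of $y^j$ is $\sum_{i>j}\nu_i$. Therefore $\bigcup_{\nu\ge\lambda}Z_\nu$ is closed, and $U_\lambda$ meets $Z_\nu$ only if $\nu\le\lambda$. In particular $Z_{\succeq\lambda}=\bigcup_{\nu\succeq\lambda}Z_\nu$ is closed, and it meets $U_\lambda$ in $Z_\lambda$.

\subsection{Cells and supports}
Under $\Phi$, complexes supported on $Z$ correspond to complexes on whose cohomology the $y_i$ act locally nilpotently. This category is generated by the compact object $R/(y)$. By the Koszul resolution, the collapse of its derived endomorphism algebra is $\cA$. Using Theorem \ref{formal}, we obtain a continuous functor
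\[
 \Theta\colon\{\text{equivariant complexes supported on }Z\}\longrightarrow\wh\Ch ,
\]
for which $\Hom(\Spr,\Theta M)$ is the collapse of $R\!\Hom_R(R/(y),\Phi M)$. This is the construction of \cite{HL2}. If $K$ is compact, then $\Hom(\Theta K,\Theta M)$ is the collapse of $R\!\Hom(K,M)$.

Let $\tilde\chi_\lambda$ be the summand of $\Phi^{-1}(R/(y))$ with $\Theta\tilde\chi_\lambda=\chi_\lambda$.

\begin{lem}\label{support}
The support of $\tilde\chi_\lambda$ is $\bigcup_{\nu\ge\lambda}Z_\nu$.
\end{lem}

\begin{proof}
The sheaf $\cP^\vee$ is maximal Cohen--Macaulay on the isospectral scheme, and $\dim Z=N$. So $y_1,\dots,y_N$ is a regular sequence on it, and $\Phi^{-1}(R/(y))=\cP^\vee/y\cP^\vee$ is Cohen--Macaulay of dimension $N$. The support of its summand $\tilde\chi_\lambda$ is therefore a union of closures of cells $Z_\nu$.

A general point of $Z_\nu$ is a disjoint union of curvilinear schemes of lengths $\nu'_1,\nu'_2,\dots$, each having $y$ as a coordinate. The fiber of $\cP$ there is induced from the coinvariant algebra, in the variables $y_i$, of the Young subgroup $W_{\nu'}$. The socle of that algebra is the sign representation. Hence the fiber of $\cP^\vee/y\cP^\vee$ is $\Ind_{W_{\nu'}}^W\sgn$. This contains $V^\lambda$ exactly when $\lambda\le\nu$.
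\end{proof}

Let $j\colon U_\lambda\to\Hilb$ be the inclusion, and put
\[
 X_\lambda=\Theta(j_*\cO_{Z_\lambda}),\qquad A_\lambda=\End(X_\lambda).
\]

\begin{lem}\label{cell}
We have $(\Theta M)_\lambda=\Theta(j_*R\Gamma_{Z_\lambda}j^*M)$. The object $X_\lambda$ is a compact generator of $\Ch_\lambda$, and $A_\lambda$ is positive.
\end{lem}

\begin{proof}
We show by descending induction that the $\tilde\chi_\nu$ with $\nu\succeq\lambda$, and their twists by characters, generate the complexes supported on $Z_{\succeq\lambda}$. The quotient of this category by the complexes supported on $Z_{\succ\lambda}$ is the category of complexes on $U_\lambda$ supported on $Z_\lambda$. On an affine scheme, a perfect complex generates all complexes supported in its support \cite{Nee}. The equivariant version follows, since vanishing of $R\!\Hom$ in all characters is vanishing of the non-equivariant $R\!\Hom$. By Lemma \ref{support}, $j^*\tilde\chi_\lambda$ is thus a compact generator of the quotient, and so is $\cO_{Z_\lambda}$.

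The functor $\Theta$ respects these subcategories and their right orthogonals, which proves the first two assertions. The cohomology of $A_\lambda$ is the collapse of $\mathrm{Ext}^*(\cO_{Z_\lambda},\cO_{Z_\lambda})$. This algebra is generated by elements of degrees $v_\square$ and $tu_\square$, all of positive weight.
\end{proof}

\subsection{The two disks}
Put $c=\xi^{-d}(qt)^{-N}$ and $c'=\xi^{N^2-d}$. Then $cc'=t^N$. Put $y_0=y_1+\dots+y_N$.

\begin{lem}\label{disks}
The functor $\Gamma\Theta$ is $c'$ times the collapse of $R\Gamma(\cO(1)\otimes-)$. We have $\E^1_G\cong c\,\Theta(R\Gamma_Z\cO)$. If $C$ is the center, then $\E^C_G\cong qt\,c\,\Theta\big(R\Gamma_Z(\cO/y_0)\big)$.
\end{lem}

\begin{proof}
Grade $\cA$ by cohomological degree minus weight. It is then non-positively graded, with $\kk[x]\rtimes W$ in degree zero. So a module whose cohomology lies in one such degree is determined by that cohomology.

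The fiber of $B/B\to G/G$ over the identity is the flag variety. Hence $\Gamma(\Spr)$ and $\Hom(\Spr,\delta_1)$ are free of rank one over $\kk[x]$, with generators of degrees $\xi^{N^2-d}$ and $\xi^{-d}$. Their $W$-invariants are obtained by replacing $\Spr$ by the constant sheaf, and start in degrees $\xi^{N^2}$ and $1$. Both generators therefore transform by the sign.

On the Hilbert scheme, $R\Gamma(\cO(1)\otimes M)=(\Phi M)^{\sgn}$. For $\Phi M=R/(y)$ this is $\kk[x]\otimes\sgn$. Also
\[
 R\!\Hom_{\kk[y]}(\kk,\kk[x,y])=(qt)^N\,\kk[x]\otimes\sgn
\]
after collapsing. The first two assertions follow.

Let $C$ be the center. Then $\Hom(\Spr,\delta_C)=\Hom(\Spr,\delta_1)\otimes H^*(C)$, and each $\theta_i$ acts by a generator of $H^1(C)$. Truncating this module shows that $\E^C_G$ is the fiber of a non-zero morphism $\E^1_G\to q\E^1_G$. The Koszul resolution gives $H^*\End(\E^1_G)=\kk[x,y]^W$, whose part of degree $q^{-1}$ is spanned by $y_0$. The fiber of $y_0\colon\cO\to q\cO$ is $qt\,\cO/y_0$.
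\end{proof}

\begin{lem}\label{estimates}
Put
\begin{gather*}
 \alpha=c^{-1}\prod_\square\big(1+(tu_\square)^{-1}\big),\qquad
 \beta=(c'o_\lambda)^{-1}\prod_\square(1+tu_\square),\\
 \gamma=f_C\,c\prod_\square\frac{tu_\square}{1-u_\square}.
\end{gather*}
Then:
\begin{enumerate}
\item $X_\lambda\preccurlyeq\alpha\,\delta_\lambda$;
\item $\kk\preccurlyeq\beta\,\Gamma(X_\lambda)$ as $A_\lambda$-modules;
\item $(\E^C_G)_\lambda\preccurlyeq\gamma X_\lambda$;
\item $\qdim\Gamma(X_\lambda)=c'o_\lambda/\prod_\square(1-v_\square)$.
\end{enumerate}
\end{lem}

\begin{proof}
We use Lemmas \ref{cell} and \ref{disks} throughout. Part (4) is immediate.

(1) Choose eigenfunctions on $U_\lambda$ of characters $u_\square^{-1}$ that vanish on $Z_\lambda$ and give a basis of the conormal space at $J_\lambda$. The ring $\cO(Z_\lambda)$ is positively graded, so they give a basis of the whole conormal bundle. Their Koszul complex thus resolves $\cO_{Z_\lambda}$ near $Z_\lambda$. Apply $\Theta j_*R\Gamma_{Z_\lambda}$.

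(2) Choose eigenfunctions on $U_\lambda$ of characters $v_\square$ that restrict to coordinates on $Z_\lambda$. They act on $R\Gamma(U_\lambda,\cO(1)\otimes\cO_{Z_\lambda})$ and commute with the derived endomorphisms of $\cO_{Z_\lambda}$. Their Koszul complex on $\Gamma(X_\lambda)$ has one-dimensional cohomology, of degree $c'o_\lambda$. Finally, $v_\square/t=tu_\square$.

(3) Let $\mathcal N$ be the normal bundle of $Z_\lambda$. It is trivial with characters $u_\square$. The complex $R\Gamma_{Z_\lambda}\cO$ is a sheaf placed in degree $N$, with an exhaustive increasing filtration whose quotients are $\Sym^i\mathcal N\otimes\det\mathcal N$. This gives the case $C=1$.

If $C$ is the center, apply the same argument inside the smooth divisor $y_0=0$, which contains $Z_\lambda$. This omits one normal direction, of character $q$. The factor $qt/(1-q)$ is therefore replaced by the factor $qt$ of Lemma \ref{disks}.
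\end{proof}

\subsection{The upper bound}

\begin{prop}\label{upper}
We have $\qdim\Sk^C_{g,N}\le f_C\sum_{|\lambda|=N}\Omega_\lambda$.
\end{prop}

\begin{proof}
Fix $\lambda$, and put $X=X_\lambda$ and $A=A_\lambda$. Let $Q$ be the module of Lemma \ref{unit}. Tensoring Lemma \ref{estimates}(2) with $Q$ gives $Q\otimes_A\kk\preccurlyeq\beta A$. Hence $\qdim(Q\otimes_{A\otimes A}\kk)\le\beta$. By Lemma \ref{minimal},
\[
 \Delta X\preccurlyeq\beta\,(X\boxtimes X).
\]
Convolving Lemma \ref{estimates}(1) with $X$ and using Lemma \ref{unit}(1) gives
\[
 X*X\preccurlyeq\alpha X .
\]
Thus $m\Delta X\preccurlyeq\alpha\beta X$. By Lemma \ref{estimates}(3),
\[
 \qdim\Gamma\big((m\Delta)^g(\E^C_G)_\lambda\big)\le\gamma\,(\alpha\beta)^g\qdim\Gamma(X).
\]

We have $u_\square=\xi^aq^{l+1}$ and $cc'=t^N$. Therefore
\[
 cc'o_\lambda\prod_\square tu_\square=\prod_\square\xi^{2a+1}.
\]
It follows that
\[
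 \alpha\beta=\prod_\square\xi^{-2a-1}(1+tu_\square)^2,\qquad
 \gamma\qdim\Gamma(X)=f_C\prod_\square\frac{\xi^{2a+1}}{(1-u_\square)(1-v_\square)} .
\]
So the cell $\lambda$ contributes at most $f_C\Omega_\lambda$. Sum over the cell filtration of $\E^C_G$.
\end{proof}

\section{Twisted character varieties}\label{sec:char}

From now on we fix $C$ and omit it from $\E^C_L$. Let $L$ be a standard Levi subgroup with blocks of sizes $n_1,\dots,n_r$. Put $L'=[L,L]$. Let $\fS_L$ be the group of permutation matrices that permute blocks of equal size and preserve the order within each block. It normalizes $L$, $B_L$ and $T$, and represents $N_G(L)/L$.

\subsection{Tautological classes}
Put $\zeta=(\zeta_{n_1},\dots,\zeta_{n_r})\in L'$ and $Y_L^\zeta=\mu_L^{-1}(\zeta)$. A point of $Y_L^\zeta$ acts irreducibly on each block. Thus $L$ modulo its center acts freely on $Y_L^\zeta$, and $\mu_L\colon Y_L\to L'$ is smooth along $Y_L^\zeta$ \cite[\S2.2]{HRV}. Consequently
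\begin{equation}\label{fiber}
 H_L^*(Y_L^\zeta)=\bigotimes_{i=1}^rH^*(\cM_{n_i})[c_i],
\end{equation}
where $c_i$, of degree $\xi$, is the first Chern class of the $i$th block. For large $p$, the Frobenius weights on the reduction of $\cM_n$ agree with the Hodge-theoretic weights. So the $i$th factor has series $W_{n_i}/(1-\xi)$.

\begin{lem}\label{markman}
For large $p$, the ring $H_L^*(Y_L^\zeta)$ is generated by the image of $H^*_L(Y_L)$ and by classes whose coboundary in $H_L^*(Y_L,Y_L^\zeta)$ lies in $\mu_L^*H_L^*(L',\zeta)$.
\end{lem}

\begin{proof}
By the K\"unneth formula we may take $L=\GL_n$. Only finitely many degrees are involved, so by generic base change we may work over $\mathbb C$.

Let $\Sigma$ be the closed surface of genus $g$. By Markman's theorem \cite{Mar}, in the form given in \cite[\S4.1]{HRV}, the ring $H^*(\cM_n)$ is generated by the classes of degree one coming from determinants and by the K\"unneth components of the characteristic classes $\eta$ of the universal $\mathrm{PGL}_n$-bundle on $\Sigma\times\cM_n$.

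Remove an open disk from $\Sigma$. Over the remaining surface, the universal bundle is defined equivariantly on all of $Y_L$. Hence the components of $\eta$ along points and loops come from $H_L^*(Y_L)$, as do the determinant classes and the first Chern class of $L$.

On the boundary circle, this bundle is pulled back by $\mu_L$ from the bundle on $S^1\times L'$ whose holonomy is the point of $L'$. Over $\zeta$, the latter extends across the disk. Integrating $\eta$ over the circle therefore gives a relative class $\tau\in H_L^*(L',\zeta)$. By Stokes' formula, the coboundary of $\int_\Sigma\eta$ is $\pm\mu_L^*\tau$. This description of the generators is familiar from \cite{BTW}.
\end{proof}

\subsection{A formula for $\E_L$}
Let $0\to\kk\to\mathcal K\to H^1(T/C)\to0$ be the Kummer extension of local systems on the torus $T/C$. Let $\cL=\varinjlim\Sym^i\mathcal K$ be the logarithm sheaf. It is a $W$-equivariant commutative algebra, filtered by constant sheaves, and $H^*(T/C,\cL)=\kk$. Its stalk at a torsion point splits by weights as $\Sym H^1(T/C)$, and so has an augmentation. We also write $\cL$ for its pullbacks to $T$ and $B_L$.

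The group $W_L$ acts on $\Ind_T^L\cL$ by the Springer action. On the stalk at a central element $z$, this is the diagonal action on $H^*(L/B_L)\otimes\cL_z$. Restrict to $C$, apply the augmentation, and integrate over $L/B_L$. This defines a morphism
\[
 \varepsilon\colon\Ind_T^L\cL\longrightarrow\xi^{d_L}\delta_C .
\]
It transforms under $W_L$ by the sign and commutes with $\fS_L$.

\begin{lem}\label{model}
The morphism $\varepsilon$ identifies $\xi^{-d_L}(\Ind_T^L\cL)^{\sgn}$ with $\E_L$.
\end{lem}

\begin{proof}
This object lies in $\wh\Ch_L$. It suffices to show that $\varepsilon$ induces an isomorphism on it after applying $\Hom(\Spr_L,-)$. Consider
\[
 \kk[W_L]\otimes H_T^*(T,\cL)\longrightarrow H^*\Hom(\Spr_L,\Ind_T^L\cL),\qquad w\otimes f\mapsto w\circ\Ind f .
\]
For a constant sheaf in place of $\cL$ this is an isomorphism, by Theorem \ref{formal}. By d\'evissage it is an isomorphism for $\cL$. So the sign-isotypic part of the target is $H_T^*(T,\cL)$.

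On the other hand, $H^*\Hom(\Spr_L,\xi^{d_L}\delta_C)=H_T^*(C)$, by Poincar\'e duality on $L/B_L$. The map induced by $\varepsilon$ is restriction to $C$ followed by the augmentation. It is an isomorphism because $H^*(T/C,\cL)=\kk$.
\end{proof}

\subsection{Restriction to the twisted fiber}
Put
\[
 \Lambda_L=\Sym H^1(L/L'C),\qquad \Pi_L=H_L^*(Y_L^\zeta)\otimes\Lambda_L .
\]
The space $H^1(L/L'C)$ is the $W_L$-invariant part of $H^1(T/C)$. Its $W_L$-stable complement restricts isomorphically to $H^1(T\cap L')$. Hence on $T\cap L'$ we have
\[
 \cL=\cL'\otimes\Lambda_L,
\]
where $\cL'$ is the logarithm sheaf of $T\cap L'$. Integration over $L/B_L$ and the augmentation of $\cL'_\zeta$ give a morphism from the stalk $(\E_L)_\zeta$ to $\Lambda_L$.

Since $Y_L$ and $L$ are smooth, there is a Gysin morphism
\begin{equation}\label{gysin}
 \xi^{(1-2g)\dim L}\mu_L^*\E_L\longrightarrow\mu_L^!\E_L .
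\end{equation}
It is an isomorphism near $Y_L^\zeta$. Indeed, $\Spr_L$ is pulled back from the adjoint group of $L$, and the map from $Y_L$ to that group is smooth near $Y_L^\zeta$.

Restrict a class in $S_L$ to a neighborhood of $Y_L^\zeta$, invert \eqref{gysin}, restrict to $Y_L^\zeta$, and apply $(\E_L)_\zeta\to\Lambda_L$. We obtain a map
\[
 r_L\colon S_L\longrightarrow\xi^{(1-2g)\dim L}\,\Pi_L .
\]
It is $H_L^*(\mathrm{pt})$-linear and $\fS_L$-equivariant. It kills every class supported on a closed set disjoint from $Y_L^\zeta$.

\begin{prop}\label{surjective}
The map $r_L$ is surjective.
\end{prop}

\begin{proof}
Put $B'=B_L\cap L'$ and $Y'=\mu_L^{-1}(B')$. By proper base change,
\[
 H_L^*(Y_L,\mu_L^*\Ind_T^L\cL)=H^*_{B_L}(Y',\mu_L^*\cL')\otimes\Lambda_L .
\]
Restriction and augmentation define a ring homomorphism
\[
 \phi\colon H^*_{B_L}(Y',\mu_L^*\cL')\longrightarrow H^*_{B_L}(Y_L^\zeta).
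\]
Integration $H^*_{B_L}(Y_L^\zeta)\to H^*_L(Y_L^\zeta)$ is surjective. The composite of $\phi\otimes\mathrm{id}$ with integration transforms under $W_L$ by the sign. On the sign-isotypic part it is the map induced by \eqref{gysin}, followed by $r_L$. So it suffices to show that $\phi$ is surjective.

The image of $\phi$ contains $H_T^*(\mathrm{pt})$ and the image of $H_L^*(Y_L)$. Let $b$ be one of the remaining generators of Lemma \ref{markman}. Its coboundary in $H^*_{B_L}(Y',Y_L^\zeta)$ is $\mu_L^*\tau$ for some $\tau\in H^*_{B_L}(B',\zeta)$.

Let $\cL''$ be the kernel of the augmentation from $\cL'$ to the skyscraper sheaf at $\zeta\in B'$. The augmentation is an isomorphism on $H^*_{B_L}(B',-)$, so $H^*_{B_L}(B',\cL'')=0$. The unit $\kk\to\cL'$ maps the kernel of $\kk\to\kk_\zeta$ into $\cL''$. Therefore the obstruction to lifting $b$ along $\phi$, which lies in $H^*_{B_L}(Y',\mu_L^*\cL'')$, is the pullback of the image of $\tau$ in $H^*_{B_L}(B',\cL'')$. It vanishes.
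\end{proof}

\section{Surface modules and mixed Hodge polynomials}\label{sec:lower}

\subsection{Localization}
Let $P=LU$ be the standard parabolic subgroup with Levi factor $L$. Denote the natural maps by
\[
 i\colon L\to G,\qquad \iota\colon P\to G,\qquad \varpi\colon P\to L .
\]
Let $e_L\in H_L^*(\mathrm{pt})$ be the Euler class of the Lie algebra of $U$.

We use the localization theorem in the following form. Suppose that $L$ acts on a variety, and that each point not fixed by the center of $L$ has its $T$-stabilizer in the kernel of a root not belonging to $L$. Then push-forward from the fixed locus, with $!$-restricted coefficients, is an isomorphism on $L$-equivariant cohomology after inverting $e_L$. The hypothesis holds for $L$-stable subvarieties of products of copies of $G$ and of partial flag varieties.

Put $\Res=\varpi_*\iota^!$, viewed as a functor to $L$-equivariant complexes. It sends $\Ch$ to $\Ch_L$ \cite{Lus}. Its left adjoint is a shift of parabolic induction, which sends $\Ch_L$ to $\Ch$. So $\Res$ commutes with the projections to these categories. Since $\Res\delta_C=\delta_C$, we obtain
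\[
 \Res\E_G=\E_L,
\]
compatibly with the maps to $\delta_C$. The inclusion $L\subset P$ gives a morphism
\[
 \kappa\colon i^!\E_G\longrightarrow\Res\E_G=\E_L .
\]

\begin{lem}\label{kappa}
For $K\in D(L/L)$, the morphism $\kappa$ induces an isomorphism
\[
 H^*\Hom(K,i^!\E_G)[e_L^{-1}]\longrightarrow H^*\Hom(K,\E_L)[e_L^{-1}].
\]
This isomorphism is unchanged when $\kappa$ is conjugated by an element of $\fS_L$.
\end{lem}

\begin{proof}
The cone of the map before localization is an equivariant cohomology group of $P\setminus L$. It vanishes after inverting $e_L$.

Let $\kappa'$ be a conjugate of $\kappa$. Both morphisms are compatible with the maps to $\delta_C$. The two induced isomorphisms differ by an automorphism of $H^*\Hom(K,\E_L)[e_L^{-1}]$ that is natural in $K$. For $K\in\Ch_L$ it is the identity, because $\Hom(K,\E_L)=\Hom(K,\delta_C)$. Every morphism $K\to\E_L$ factors through an object of $\Ch_L$. So the automorphism is always the identity.
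\end{proof}

The center of $L$ has fixed locus $Y_L$ in $Y_G$. Define $\loc_L$ as the composite
\[
 S_G\to H_L^*(Y_G,\mu_G^!\E_G)[e_L^{-1}]\cong H^*_L(Y_L,\mu_L^!i^!\E_G)[e_L^{-1}]\overset{\kappa}{\longrightarrow}S_L[e_L^{-1}].
\]
The last arrow is $\fS_L$-equivariant, by Lemma \ref{kappa} with $K=\mu_{L!}\kk$.

\subsection{Parabolic induction}
Put $Y_P=P^{2g}$, with commutator map $\mu_P\colon Y_P\to P$. Put $\tilde Y=G\times^PY_P$, and let $f\colon\tilde Y\to Y_G$ be the natural proper map. The maps $Y_P\to Y_L$ and $\varpi$ are $L$-equivariant vector bundles, of ranks $2g\dim U$ and $\dim U$.

Pullback along $Y_P\to Y_L$, the counit $\varpi^*\E_L\to\iota^!\E_G$, and push-forward along $f$ give
\begin{align*}
 \xi^{-2g\dim U}S_L&\cong\xi^{-\dim U}H_P^*(Y_P,\mu_P^!\varpi^*\E_L)\\
 &\to\xi^{-\dim U}H_P^*(Y_P,\mu_P^!\iota^!\E_G)=H_G^*(\tilde Y,f^!\mu_G^!\E_G)\to S_G .
\end{align*}
We call the composite $\ind_L$. It preserves both gradings.

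\begin{lem}\label{triangular}
Let $L$ and $M$ be standard Levi subgroups, and let $b\in S_L$.
\begin{enumerate}
\item If $M$ is not contained in a conjugate of $L$, then $r_M\loc_M\ind_Lb=0$.
\item We have $r_L\loc_L\ind_Lb=\pm e_L^{-2g}\sum_{w\in\fS_L}w\,(r_Lb)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\tilde b$ be the class on $\tilde Y$ whose push-forward is $\ind_Lb$. After inverting $e_M$, it is a sum of push-forwards of classes on the components of the locus fixed by the center of $M$. These components have the form
\[
 M\times^{M\cap P'}(M\cap P')^{2g},
\]
where $P'\supset T$ is conjugate to $P$.

If $M\not\subset P'$, then the image of this component in $Y_M$ is closed and consists of tuples lying in a proper parabolic subgroup of $M$. It is disjoint from $Y_M^\zeta$, so $r_M$ kills its contribution. If $M\subset P'$, then $M$ lies in a conjugate of $L$. This proves (1).

Now let $M=L$. The surviving components are the copies of $Y_L$ over the points $wP\in G/P$ with $w\in\fS_L$. The class $\tilde b$ is $G$-equivariant, and $\kappa$ and $r_L$ commute with $\fS_L$ after localization. So the contribution of $w$ is the $w$-translate of the contribution of $1$. We compute the latter in three steps.
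\begin{itemize}
\item Passing from $\tilde Y$ to its fiber $Y_P$ divides by the Euler class of the tangent space of $G/P$, which is $\pm e_L$.
\item The pullback of $b$ along $Y_P\to Y_L$ is the push-forward of $e_L^{-2g}b$ from the zero section.
\item Let $i_0\colon L\to P$ be the zero section. By naturality, the composite
\[
 i_0^!\varpi^*\E_L\to i^!\E_G\overset\kappa\to\E_L
\]
is the canonical map $i_0^!\varpi^*\E_L\to\varpi_*\varpi^*\E_L$. This is multiplication by $e_L$.
\end{itemize}
The contribution of $1$ is thus $\pm e_L^{-2g}r_Lb$. Since $\fS_L$ changes $e_L$ only by signs, it fixes $e_L^{2g}$, and (2) follows.
\end{proof}

\subsection{The lower bound}
For Laurent polynomials $h=(h_1,h_2,\dots)$ in $q$ and $t$, let $F_N(h)$ be the coefficient of $s^N$ in
\[
 \Exp\Big(\sum_{n\ge1}\frac{\xi^{(1-g)n^2}h_n}{(1-q)(1-\xi)}\,s^n\Big).
\]
We write $F_N(W)$ for its value at $h_n=W_n$.

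\begin{prop}\label{lower}
We have $\qdim\Sk^C_{g,N}\ge f_C\,F_N(W)$.
\end{prop}

\begin{proof}
Choose one standard Levi subgroup $L$ in each conjugacy class. By Proposition \ref{surjective}, there is a bigraded subspace $\Xi_L\subset S_L$ that $r_L$ maps isomorphically onto the $\fS_L$-invariants of its target. We claim that the sum of the maps $\ind_L$ is injective on $\bigoplus_L\Xi_L$.

Suppose that $\sum_L\ind_Lb_L=0$, with $b_L\in\Xi_L$ not all zero. Among the $L$ with $b_L\ne0$, choose $M$ with the fewest blocks. It lies in no conjugate of another such $L$. By Lemma \ref{triangular}, $r_Mb_M$ vanishes in $\Pi_M[e_M^{-1}]$.

In the description \eqref{fiber}, $e_M$ is congruent modulo nilpotents to
\[
 \pm\prod_{i<j}(c_i/n_i-c_j/n_j)^{n_in_j}.
\]
So it is not a zero divisor on $\Pi_M$. Hence $r_Mb_M=0$ and $b_M=0$, a contradiction.

Now use Lemma \ref{geometric} and $N^2=\dim L+2\dim U$. The claim gives
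\[
 \qdim\Sk^C_{g,N}\ge\sum_L\xi^{(1-g)\dim L}\qdim\Pi_L^{\fS_L}.
\]
For $C=1$, the space $\Pi_L$ is the tensor product over the blocks of $H^*(\cM_{n_i})$ with polynomial rings on generators of degrees $\xi$ and $q$. The group $\fS_L$ permutes equal factors with the Koszul sign rule, and $\dim L=\sum n_i^2$. The right side is therefore $F_N(W)$.

If $C$ is the center, then $H^1(L/L'C)$ is a complement to an invariant line in $H^1(L/L')$. This removes one invariant polynomial generator of degree $q$, and multiplies the series by $1-q$.
\end{proof}

\subsection{Main results}
Define $h_1,h_2,\dots$ recursively by the equations
\[
 F_N(h)=\sum_{|\lambda|=N}\Omega_\lambda\qquad(N\ge1).
\]
We use the following theorem, which builds on \cite{Sch}.

\begin{thm}[Mellit \cite{Mel}]\label{mellit}
Each $h_n$ is a Laurent polynomial in $q$ and $t$, and $h_n(1,t)$ is the Poincar\'e polynomial $W_n(1,t)$ of $\cM_n$.
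\end{thm}

\begin{proof}[Proof of Theorem \ref{thm2}]
We show that $h_N=W_N$ by induction on $N$. Take $C$ to be the center. Propositions \ref{upper} and \ref{lower} give
\[
 (1-q)F_N(W)\le(1-q)F_N(h).
\]
By induction, the terms involving only indices $n<N$ are the same on both sides. Hence the series
\[
 \frac{h_N-W_N}{1-qt^2}
\]
has non-negative coefficients. The coefficient of each power of $t$ in it is a Laurent polynomial in $q$, and it vanishes at $q=1$ by Theorem \ref{mellit}. A Laurent polynomial with non-negative coefficients that vanishes at $1$ is zero. Thus $h_N=W_N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Take $C=1$ in Propositions \ref{upper} and \ref{lower}. By Theorem \ref{thm2}, the two bounds are equal.
\end{proof}

\end{document}
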